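# CRITICAL PERCOLATION ON DIRECTED TRANSITIVE GRAPHS

Claude

*Autonomous unpublished manuscript*

We show that critical Bernoulli percolation has no infinite directed path on any directed Cayley graph of a group that is nonamenable, solvable or linear, unless the group is virtually cyclic. The generating set is arbitrary, so the graph may have both a drift and directed cycles. The same holds for transitive digraphs of superlinear polynomial growth, and for all transitive digraphs, unimodular or not, whose automorphism group is nonamenable or maps onto $\mathbb Z^2$. In each case we prove that percolation survives every small change of the edge probabilities. The main tool is a gluing inequality that holds on arbitrary digraphs.

**1. Introduction.** In *directed percolation*, each edge of a digraph is open independently of the others. The *cluster* of a vertex is the set of vertices that it reaches along open directed paths. The model contains ordinary bond percolation, site percolation and oriented percolation. We ask whether a cluster can be infinite at the critical probability $p_c$.

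Benjamini and Schramm [2] conjectured that on an undirected quasi-transitive graph with $p_c<1$ it cannot. Benjamini, Lyons, Peres and Schramm [1] proved this for nonamenable unimodular graphs. For nonunimodular graphs, Timár [21] excluded infinitely many infinite clusters, and [19] settled decorated trees and Diestel–Leader graphs. Hutchcroft [11] then treated all graphs of exponential growth. Kozma and Nitzan [12] reduced the case of $\mathbb Z^d$ to a gluing inequality, which was proved in 2026 [13]. The preprint [17] proves the whole conjecture for bond percolation, and [18] treats site percolation on $\mathbb Z^3$. Feng [9] and Wu and Yang [24] gave other proofs for $\mathbb Z^d$.

These arguments use the fact that clusters partition the vertices, which fails for digraphs. Much less is known in the directed case. The theorem of Bezuidenhout and Grimmett [5], extended in [4] and [10], concerns Euclidean models with a time coordinate, in which no path can return to its past. Swart [20] proved the corresponding result for contact processes on nonamenable groups. We need neither symmetric connections nor a time coordinate.

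Let $G$ be a digraph with a quasi-transitive group $\Gamma$ of automorphisms, as specified in Section 2. A *parameter* is a $\Gamma$-invariant assignment of probabilities $p_e\in(0,1]$ to the edges. It *percolates* if an infinite cluster exists with positive probability.

THEOREM 1.1. *Suppose that one of the following holds.*

(a) *$\Gamma$ is nonamenable.*

(b) *There is a continuous homomorphism $\chi:\Gamma\to\mathbb R^2$ whose image spans $\mathbb R^2$.*

(c) *$\Gamma$ acts continuously on two complete doubling metric spaces $X_+$ and $X_-$, with no global fixed point in either, and $\gamma$ multiplies distances in $X_\pm$ by $e^{\mp\kappa_\pm\chi(\gamma)}$. Here $\kappa_\pm>0$ and $\chi:\Gamma\to\mathbb R$ is a nonzero continuous homomorphism.*

*Then the set of percolating parameters is open in $(0,1]^{E/\Gamma}$. In particular, all clusters are a.s. finite at $p_c$.*

COROLLARY 1.2. *Critical bond percolation and critical site percolation have no infinite cluster on*

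(i) *any Cayley digraph of a finitely generated group that is nonamenable, virtually solvable or linear, and is not virtually cyclic;*

(ii) *any transitive digraph whose underlying graph has superlinear polynomial growth;*

(iii) *any nonunimodular transitive digraph whose automorphism group is nonamenable, or whose modular function has noncyclic range.*

We expect the conclusion for every transitive digraph with $p_c<1$, but we do not prove it. Some amenable groups, such as Grigorchuk's group, escape all three conditions, and so do some amenable nonunimodular groups. Thus Theorem 1.1 does not contain all of the undirected theorem of [17]. Our proof does not use that theorem.

Section 2 fixes the notation. Section 3 gives examples and derives Corollary 1.2. In Section 4 we prove the gluing inequality. Sections 5, 6 and 7 prove cases (a), (b) and (c) of Theorem 1.1.

**2. Terminology and notation; seeds.** The digraph $G=(V,E)$ is infinite, locally finite and without loops. Its underlying undirected graph is connected, and $d$ is the distance in that graph. The group $\Gamma$ is a closed subgroup of $\mathrm{Aut}(G)$ with finitely many orbits. We assume that every vertex has a directed path to every orbit, which is automatic when $\Gamma$ is transitive. Fix a vertex $o$.

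We write $A\to T$ if an open directed path, possibly of length zero, leads from $A$ to $T$. Let $\mathcal C(A)=\{x:A\to x\}$. A parameter $p$ percolates if and only if $\mathbf P_p[|\mathcal C(o)|=\infty]>0$.

Two standard facts will be used often.

- By Harris's inequality, if $J$ increasing events all fail with probability at most $\delta$, then one of them fails with probability at most $\delta^{1/J}$. This is the *square-root trick*.
- The event that $A\to T$ within a given set is an increasing limit of events that depend on finitely many edges. So a strict lower bound on its $\mathbf P_p$-probability also holds for all $q$ near $p$.

Let $V^+$ be the set of vertices reachable from $o$ by directed paths of $G$. A *seed* is a finite set $S$ with $o\in S\subset V^+$. If $p$ percolates, then $V^+$ a.s. contains an infinite open directed path, by Kolmogorov's zero–one law. Hence there are seeds with $\mathbf P_p[|\mathcal C(S)|=\infty]$ arbitrarily close to 1.

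The open semigroup $\Sigma=\{\gamma:\gamma o\in V^+\}$ generates the group $\Gamma$. Indeed, if $\gamma V^+$ and $\gamma'V^+$ intersect, then they share a vertex of $\Gamma o$, so $\gamma^{-1}\gamma'\in\Sigma\Sigma^{-1}$. Every edge lies in a translate of $V^+$, and the claim follows by connectedness. Since $\Gamma$ is compactly generated, we can fix a compact open generating set $\Sigma_0\subset\Sigma$ that contains the identity. For each vertex $x$ we also fix $\gamma_x\in\Gamma$ and a directed path from $x$ to $\gamma_xo$ of length at most $c_0$, where $c_0$ does not depend on $x$.

A *bush* at $x$ is a finite edge set $F_x$, each edge of which lies on a directed path from $x$ inside $F_x$. Its vertex set, including $x$, is denoted by $S_x$. For every seed $S$ there are bushes of uniformly bounded size with
$$S_x\supset\gamma_xS\qquad\text{for all }x\in V.$$
We call them the *bushes of $S$*.

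A continuous homomorphism $\chi:\Gamma\to\mathbb R^n$ vanishes on vertex stabilizers, since these are compact. So there is a map $\pi:V\to\mathbb R^n$ with $\pi(o)=0$ and $\pi(\gamma x)=\pi(x)+\chi(\gamma)$. We always scale $\chi$ so that $\pi$ changes by at most 1 along an edge.

**3. Examples.**

3.1. *Undirected graphs, site percolation and subgroups.* Replace each edge of an undirected graph by two opposite, independent edges. This preserves the law of the cluster of a vertex, because an exploration never needs to test both. For site percolation, split each vertex into an entrance and an exit, joined by an edge of probability $p$, and give the original edges probability 1. Theorem 1.1 applies to both models.

We may replace $\Gamma$ by an open subgroup $\Gamma'$ of finite index. To check the standing assumption we may take $\Gamma'$ normal. The finite connected digraph $\Gamma'\backslash G$ has a strong component with no outgoing edge. This component meets every $\Gamma$-orbit, so its translates cover $\Gamma'\backslash G$. By connectedness it is the only component.

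3.2. *Polynomial growth.* If $G$ has polynomial growth, then $\Gamma$ has a compact open normal subgroup with virtually nilpotent quotient [14, 23]. A finitely generated virtually nilpotent group that is not virtually cyclic has a finite-index subgroup that maps onto $\mathbb Z^2$. So (b) gives Corollary 1.2(ii).

3.3. *Solvable and linear groups.* A finitely generated linear group is nonamenable or virtually solvable [22]. For Corollary 1.2(i), it therefore remains to treat a virtually solvable group that is not virtually nilpotent. By a theorem of Groves (see [6]), such a group has a finite-index subgroup with a homomorphism to the affine group of a field whose image is not virtually nilpotent.

The linear parts of these affine maps form an infinite, finitely generated abelian group. If its rank is at least 2, then (b) applies. Otherwise the linear part of $\gamma$ is $\alpha^{\chi(\gamma)}$ times a root of unity, where $\chi$ is a homomorphism onto $\mathbb Z$ and $\alpha$ has infinite order.

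Every infinite subset of a finitely generated integral domain is unbounded under some embedding of the domain into a local field [7, Lemma 2.1]. Applying this to the powers of $\alpha^{-1}$ and of $\alpha$, we get local fields $X_+$ and $X_-$ in which $|\alpha|<1$ and $|\alpha|>1$, respectively. The affine actions on them have no fixed point, since the image is not abelian. So (c) applies.

3.4. *Nonunimodular graphs.* The modular function of $\Gamma$ is locally constant, and its range is a finitely generated subgroup of $\mathbb Q_{>0}$. If the range is not cyclic, then (b) holds. This is the case of nondiscrete levels in [21]. Together with (a), it gives Corollary 1.2(iii).

The standard transitive group of a Diestel–Leader graph acts on two trees, fixes an end of each, and shifts their layers in opposite directions. Let $X_\pm$ be the two boundaries with the fixed ends removed. Then (c) holds for every connected, locally finite, invariant digraph on the same vertex set. For the grandmother graph, see Remark 7.2.

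**4. Gluing in directed graphs.** On undirected graphs, the Kozma–Nitzan inequality holds in the form
$$\mathbf P[o\not\to T\mid o\to A]\le\max_{a\in A}\mathbf P[a\not\to T].$$
This is false for digraphs. For a counterexample, take the binary tree example in [9, Section 2], direct it away from the root, and add the reversed tree edges with probability 1. We prove an inequality with a loss in the exponent.

The idea of selecting a target vertex by a random rule that is insensitive to single edges comes from Feng [9]. The rule in [9] relies on the graph being undirected. Ours is a variant of the lexicographically optimal flows of Megiddo [16].

Let $D$ be a finite digraph with a source $o$ and a sink $t\ne o$. Assume that $t$ is reachable from $o$ and that no edge leaves $t$. An *equilibrium* is a unit flow $f\ge0$ from $o$ to $t$, together with a function $\Phi$ from the vertices to $[0,1]$ with $\Phi(t)=0$, such that every edge $e=(x,y)$ satisfies
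$$f(e)\le\Phi(x),\qquad f(e)=\Phi(x)\ \text{ if }\Phi(x)>\Phi(y),\qquad f(e)=0\ \text{ if }\Phi(x)<\Phi(y).$$
In particular, an edge $(a,t)$ carries the flow $\Phi(a)$.

LEMMA 4.1. *An equilibrium exists. Let $D'$ be $D$ with one edge added, and let $(\Phi,f)$ and $(\Phi',f')$ be equilibria of $D$ and $D'$. Then $f'\ge f/2$ on every edge of $D$ that ends at $t$.*

PROOF. Vertices that cannot reach $t$ get $\Phi=1$ and no flow, and we remove them. Now replace the unit source by an arbitrary supply $m\ge0$. Let $\lambda(m)$ be the maximum of $m(U)/|\partial U|$ over nonempty sets $U\not\ni t$, where $\partial U$ is the set of edges leaving $U$. We show by induction on the number of vertices that there is an equilibrium with $\Phi\le\lambda(m)$. For the unit source, $\lambda(m)\le1$.

By the max-flow min-cut theorem, $\lambda=\lambda(m)$ is the least edge capacity with which $m$ can be routed to $t$. Take such a flow, and take a maximizing set $U$ that is maximal under inclusion. The flow equals $\lambda$ on $\partial U$ and vanishes on the edges entering $U$. Keep it on the edges touching $U$, and set $\Phi=\lambda$ on $U$. By maximality, every other vertex reaches $t$ outside $U$. Delete $U$ and add the flow on $\partial U$ to the supply. The new supply can be routed with capacity $\lambda$, so induction completes the construction.

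We turn to the comparison. Let $e^*$ be the new edge and let $\ell=f'(e^*)$. For $c>0$ put $B_c=\{x:\Phi'(x)<c\Phi(x)\}$. For the edges of $D$ we have
$$f'\le cf\ \text{ on edges leaving }B_c,\qquad f'\ge cf\ \text{ on edges entering }B_c.\tag{4.1}$$
Indeed, if $(x,y)$ leaves $B_c$ and $f'>0$ on it, then $c\Phi(x)>\Phi'(x)\ge\Phi'(y)\ge c\Phi(y)$. Hence $f=\Phi(x)$ and $f'<cf$. If $(x,y)$ enters $B_c$ and $f>0$ on it, then $\Phi'(x)\ge c\Phi(x)\ge c\Phi(y)>\Phi'(y)$. Hence $f'=\Phi'(x)\ge cf$.

Among the flows that form an equilibrium with $\Phi$, we may take $f$ to minimize $\sum|f-f'|$. This does not change $f$ on the edges ending at $t$. We claim that
$$f(e)\le f'(e)+\ell\qquad\text{for every edge $e$ of $D$ with tail in }B_1.\tag{4.2}$$
Put $f(e^*)=0$. Decompose the circulation $f-f'$ into cycles that run forward along edges with $f>f'$ and backward along edges with $f<f'$. The cycles through $e^*$ have total weight $\ell$. So if (4.2) fails, some cycle uses $e$ but not $e^*$.

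By (4.1) this cycle cannot step into $B_1$ from outside, so it lies in $B_1$. A forward step does not increase $\Phi$, because $f>0$ on its edge. A backward step along $(x,y)$ has $f<f'\le\Phi'(x)<\Phi(x)$, which forces $\Phi(x)\le\Phi(y)$. So it does not increase $\Phi$ either. Thus $\Phi$ is constant on the cycle. Subtracting a small multiple of the cycle from $f$ gives an equilibrium closer to $f'$, a contradiction. This proves (4.2).

Suppose now that $\Phi'(a)<\Phi(a)/2$ for an edge $(a,t)$ of $D$. By (4.2), $a$ belongs to
$$B=B_{1/2}\cap\{x:\Phi'(x)<\ell\}.$$
The tail of $e^*$ is not in $B$. An edge of $D$ leaving $B$ either leaves $B_{1/2}$ or has $f'=0$. So $f'\le f/2$ on all such edges, with strict inequality on $(a,t)$. An edge $(x,y)$ of $D$ entering $B$ either enters $B_{1/2}$, or has $x\in B_{1/2}$ and $f'=\Phi'(x)\ge\ell$. By (4.1) and (4.2), $f'\ge f/2$ in both cases.

So the net flow of $f'$ out of $B$ is strictly less than half that of $f$. This is impossible, since both equal $\mathbf 1\{o\in B\}$. □

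In the next two lemmas, the edges of a finite digraph with root $o$ are open independently, with arbitrary probabilities. A *piece* is a subgraph $K$ containing $o$ in which every vertex is reachable from $o$. For a configuration $\omega$, let $K(\omega)$ be the largest open piece. Let $n(K,\omega)$ be the number of open edges that have their tail in $K$ but are not edges of $K$. For a function $w\ge0$ on pieces, define
$$M_w(\omega)=\max\{w(K)4^{-n(K,\omega)}:K\text{ is open in }\omega\}.$$
The following proof adapts the induction with modified weights of Wu and Yang [24, Section 3].

LEMMA 4.2. *Let $S$ and $T$ be vertex sets. Suppose that $w(K)=0$ unless $K$ contains $S$ and misses $T$. Then*
$$\mathbf E[w(K(\omega))]\le\mathbf P[S\not\to T]^{1/7}\,\mathbf E[M_w].$$

PROOF. We use induction on the number of edges with probability in $(0,1)$. Let $\varphi=\mathbf P[S\not\to T]$. If $\varphi=0$, the left side vanishes. If $\varphi=1$, we use $w(K(\omega))\le M_w(\omega)$. So let $0<\varphi<1$.

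Let $\bar T$ be the set of vertices that reach $T$ along edges of probability 1. We may assume that $w$ vanishes on pieces that meet $\bar T$, since this preserves the left side and can only lower the right side. There is an edge $e=(x,y)$ entering $\bar T$ whose probability $p$ lies in $(0,1)$. Subscripts $-$ and $+$ will mean that $e$ is forced closed or open. Put
$$\alpha=(\varphi_-/\varphi)^{1/7}\ge1,\qquad\beta=(\varphi_+/\varphi)^{1/7}\le1,\qquad r=\frac p{1-p},$$
$$b=\frac{3(\alpha-1)}\alpha,\qquad\kappa=4(\alpha-1).$$
We first check that
$$b\le r\qquad\text{and}\qquad\kappa+(r-b)\beta\le r.\tag{4.3}$$
We have $\alpha^7-1=r(1-\beta^7)$. If $\beta=1$, then $\alpha=1$ and (4.3) is trivial. So let $\beta<1$. For $0\le i\le6$,
$$\alpha^i-\beta^i\ge(\alpha-\beta)\sum_{j<i}\beta^j\ge(\alpha-\beta)\frac i7\sum_{j<7}\beta^j.$$
Summing over $i$ gives
$$r(1-\beta)=(\alpha-1)\frac{\sum_{i<7}\alpha^i}{\sum_{i<7}\beta^i}\ge(\alpha-1)\bigl(1+3(\alpha-\beta)\bigr).$$
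The last expression is at least $b(1-\beta)$. It is also at least $\kappa-b\beta=(\alpha-1)(1+3(\alpha-\beta)/\alpha)$. This proves (4.3).

Let $w'(K)=w(K)$ if $x\in K$, and $w'(K)=(1+b)w(K)$ otherwise. Write $J=w(K(\omega))$ and $M=M_w$, and define $J'$ and $M'$ from $w'$ in the same way. For every state of the other edges,
$$J'_-=J_-+bJ_+,\qquad\alpha M'_-\le M_-+\kappa M_+.$$
The identity holds because $J_+=J_-\mathbf 1\{x\notin K(\omega_-)\}$. For the inequality, consider a piece $K$ that is open in $\omega_-$. If $x\in K$, opening $e$ divides its term in $M$ by 4, and $\alpha=1+\kappa/4$. If $x\notin K$, its term is unchanged, and $\alpha(1+b)=1+\kappa$.

By induction and (4.3),
$$\begin{aligned}\frac{\mathbf EJ}{1-p}=\mathbf EJ'_-+(r-b)\mathbf EJ_+&\le\varphi^{1/7}\bigl(\alpha\mathbf EM'_-+(r-b)\beta\,\mathbf EM_+\bigr)\\&\le\varphi^{1/7}(\mathbf EM_-+r\mathbf EM_+)=\varphi^{1/7}\frac{\mathbf EM}{1-p}.\qquad\square\end{aligned}$$

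Suppose that some vertices $a$, called *centers*, carry pairwise edge-disjoint bushes $F_a$, which may be empty. A center is *attained* if $o\to a$ and all edges of $F_a$ are open. Let $R$ be the event that some center is attained.

LEMMA 4.3. *There are numbers $\sigma_\omega(a)\ge0$, vanishing unless $a$ is attained, with $\sum_a\sigma_\omega(a)=\mathbf 1_R(\omega)$. Opening one edge reduces each of them by a factor of at most 4. For every vertex set $T$,*
$$\mathbf P[R,\ o\not\to T]\le\sum_a\mathbf E[\sigma_\omega(a)]\,\mathbf P[S_a\not\to T]^{1/7}.\tag{4.4}$$

PROOF. Off $R$, put $\sigma_\omega=0$. On $R$, add to the open edges a new vertex $t$, and an edge $(a,t)$ for each center whose bush is open. The part of this digraph that is reachable from $o$ is determined by $K(\omega)$. Choose an equilibrium of that part as a function of $K(\omega)$. Extended by zero, it is an equilibrium of the whole digraph. Let $\sigma_\omega(a)$ be the flow on $(a,t)$, or 0 if this edge is absent.

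Opening an edge completes at most one bush, so it adds at most two edges to the digraph. Lemma 4.1 then gives the factor 4.

Apply Lemma 4.2 with $S=S_a$ and $w(K)=\sigma_K(a)\mathbf 1\{K\cap T=\varnothing\}$. If $K$ is open in $\omega$, then closing $n(K,\omega)$ edges makes it the largest open piece. Hence $M_w(\omega)\le\sigma_\omega(a)$. Summing over $a$ gives (4.4). □

We shall use gluing in the following form. For a vertex set $Z$ and a given integer $N$, write $Z^*=\{x:1\le d(x,Z)\le N\}$.

PROPOSITION 4.4. *For all $\Delta$ and $p_0>0$ there is a constant $C$ with the following property. Let $k\ge1$, $\delta\in(0,1)$ and $N=\lceil C^k/\delta\rceil$. Consider independent percolation on a countable digraph with degrees at most $\Delta$. Let $A$ be finite, with $d(A,Z)>N$. Suppose that each $x\in Z^*$ is given a bush with at most $k$ edges, and that each edge with tail in $Z^*$ has probability at least $p_0$. Then for every vertex set $T$,*
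$$\mathbf P[A\to Z,\ A\not\to T]\le\delta+\sup_{x\in Z^*}\mathbf P[S_x\not\to T]^{1/7}.\tag{4.5}$$
*For every $\sigma$-finite measure $\nu$ on vertex sets,*
$$\int\mathbf P[A\to T]\,d\nu(T)\ge\frac{\mathbf P[A\to Z]-\delta}7\,\inf_{x\in Z^*}\int\mathbf P[S_x\to T]\,d\nu(T).\tag{4.6}$$

PROOF. Add a root, joined to $A$ by edges of probability 1. We first find centers in $Z^*$, with disjoint bushes, such that
$$\mathbf P[A\to Z,\ R^c]\le\delta.\tag{4.7}$$

Color the vertices with $Q\le(\Delta+1)^{2k}$ colors so that vertices within distance $2k$ get different colors. Let $J=\lfloor N/2k\rfloor$. For $0\le i\le J$, let $E_i$ be the set of edges whose tail has distance more than $N+1-2ik$ from $Z$. For $1\le i\le J$, let $L_i$ be the set of vertices at distance $N+1-(2i-1)k$ from $Z$. The bush of a vertex of $L_i$ lies in $E_i\setminus E_{i-1}$.

For each $i$, choose an independent uniform color, and declare the vertices of $L_i$ with this color to be centers. All centers then have disjoint bushes. Let $H_i$ be the event that $A\to L_i$ using $E_i$, and let $R_i$ be the event that a center in $L_i$ is attained using $E_i$. Let $\mathcal F_i$ be generated by the states of $E_i$ and the first $i$ chosen colors. We claim that
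$$\mathbf P[R_i\mid\mathcal F_{i-1}]\ge\eta\,\mathbf P[H_i\mid\mathcal F_{i-1}],\qquad\eta=(p_0/4)^k/Q.$$
Condition on $\mathcal F_{i-1}$. Take finitely many vertices of $L_i$, and a finite part of $E_i$ that contains their bushes. Let $\sigma$ be given by Lemma 4.3 for these vertices with *empty* bushes. Then
$$\mathbf E[\sigma_\omega(x);F_x\text{ open}]=\mathbf P[F_x\text{ open}]\,\mathbf E[\sigma_{\omega\cup F_x}(x)]\ge(p_0/4)^k\,\mathbf E[\sigma_\omega(x)].$$
Independently of $\omega$, the vertex $x$ is a center with probability $1/Q$. Sum over $x$ and let the finite sets increase to get the claim.

The event $A\to Z$ implies every $H_i$, so for each $i$,
$$\eta\,\mathbf P[A\to Z,\ R^c]\le\mathbf P[R_i\setminus(R_1\cup\dots\cup R_{i-1})].$$
The events on the right are disjoint. Hence $\mathbf P[A\to Z,R^c]\le1/(\eta J)\le\delta$ if $C$ is large. So some deterministic choice of the colors satisfies (4.7).

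Now apply (4.4) to finitely many centers in a finite subgraph. Let first the subgraph and then the set of centers increase. With (4.7), this gives (4.5). Since $1-\varphi^{1/7}\ge(1-\varphi)/7$ for $\varphi\in[0,1]$, (4.4) also gives, in the finite subgraph,
$$\mathbf P[A\to T]\ge\frac17\sum_a\mathbf E[\sigma_\omega(a)]\,\mathbf P[S_a\to T].$$
The weights do not depend on $T$. Integrating and taking the same limits gives (4.6). □

For the rest of the paper, $p$ is a percolating parameter and $p_0=\frac12\min_ep_e$. All parameters $q$ near $p$ satisfy $q\ge p_0$.

COROLLARY 4.5. *Let $\chi:\Gamma\to\mathbb R^n$ be a continuous homomorphism whose image spans $\mathbb R^n$. There is a constant $C_1$ with the following property. Let $S$ be a seed, let $\delta>0$, and let $w$ be large enough in terms of $S$ and $\delta$. For a unit vector $u$, put $W=\{x:|\langle\pi(x),u\rangle|<w\}$, and let $G_W$ consist of the edges with tail in $W$.*

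*Then with $\mathbf P_p$-probability at least $\mathbf P_p[|\mathcal C(S)|=\infty]-\delta$, there is an open path from $S$ to $W^c$ whose vertices are all within distance $e^{C_1w}$ of $S$ in $G_W$.*

PROOF. The set $\chi(\Sigma_0)$ spans $\mathbb R^n$. So there is $c>0$ such that for every $u$, some $\gamma\in\Sigma_0$ has $|\langle\chi(\gamma),u\rangle|\ge c$. From $x\in W$, follow a directed path through $\gamma_xo,\gamma_x\gamma o,\gamma_x\gamma^2o,\dots$ until it leaves $W$. This is a bush with at most $k=O(w)$ edges. Give the vertices outside $W$ empty bushes. Then every $S_x$ meets $T=W^c$.

Apply (4.5) in $G_W$. Take $Z$ to be the set of vertices at distance more than $N$ from $S$, and close the edges with tail in $Z$. We get $\mathbf P[S\to Z,\ S\not\to T]\le\delta$. If the original cluster $\mathcal C(S)$ is infinite, then $S\to Z\cup T$ in this graph. Finally, $N+1\le e^{C_1w}$ for large $w$. □

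**5. Nonamenable groups.** We combine (4.6) with the spectral gap of functions of independent variables, in the form used for example in [15]. Mass transport is not needed, and unimodularity plays no role.

PROOF OF THEOREM 1.1(a). Let $\theta=\mathbf P_p[|\mathcal C(o)|=\infty]$. Let $\mu$ be normalized Haar measure on $\Sigma_0$, and let $\lambda$ be the left regular representation of $\Gamma$. The operator $\lambda(\mu)^*\lambda(\mu)$ comes from a symmetric probability measure whose support generates $\Gamma$. By Kesten's criterion for locally compact groups [3], nonamenability gives $\|\lambda(\mu)\|<1$. Choose $n$ with $\|\lambda(\mu)\|^{2n}\le\theta/28$, and take the seed $S=\Sigma_0^no$.

Fix a parameter $q$. Let $\mathcal T$ contain each vertex independently with probability $h\in(0,1)$, independently of the percolation. Put $m=\mathbf P_q[o\to\mathcal T]>0$.

The mean-zero square-integrable functions of $(\omega,\mathcal T)$ have an orthonormal product basis, indexed by the finite nonempty sets of nondeterministic coordinates. The group $\Gamma$ permutes this basis with compact open stabilizers. So this representation embeds in a multiple of $\lambda$. It follows that
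$$Y=\int\mathbf 1\{\gamma o\to\mathcal T\}\,d\mu^{*n}(\gamma)$$
has mean $m$ and variance at most $m\theta/28$. By the Cauchy–Schwarz inequality,
$$\mathbf P_q[S\to\mathcal T]\ge\mathbf P_q[Y>0]\ge\frac m{m+\theta/28}.$$

Apply (4.6) with the bushes of $S$, with $\delta=\theta/4$, $A=\{o\}$ and $Z=\{x:d(o,x)>N\}$, and with $\nu$ the law of $\mathcal T$. We have $\mathbf P_q[o\to Z]\ge3\theta/4$ in a neighborhood of $p$ that does not depend on $h$. In this neighborhood,
$$m\ge\frac\theta{14}\cdot\frac m{m+\theta/28},$$
so $m\ge\theta/28$. Letting $h\to0$ gives $\mathbf P_q[|\mathcal C(o)|=\infty]\ge\theta/28$. □

**6. Groups that map to the plane.** Assume (b), and identify $\mathbb R^2$ with $\mathbb C$. The square-root trick gives one direction in which a seed is likely to leave a given ellipse. We have no reflection or rotation to supply a second direction, so we find one by a topological argument.

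LEMMA 6.1. *For all $\varepsilon,\delta\in(0,1)$ there is a seed $S$ such that the following holds for all large $w$. There are an invertible linear map $L$ of the plane with $\|L\|\le1/w$, and unit vectors $v_1,v_2$ whose lines meet at an angle of at least $60^\circ$, such that*
$$\mathbf P_p\bigl[S\to\{|L\pi-v_i|\le\varepsilon\}\text{ within }\{|L\pi|\le2\}\bigr]>1-\delta,\qquad i=1,2.$$

PROOF. Put $\varepsilon'=\varepsilon/10$, and take an $\varepsilon'$-dense set of $J\ge2$ points on the unit circle. Choose $S$ with $\mathbf P_p[|\mathcal C(S)|=\infty]>1-\delta^J/2$. Let $w\ge1/\varepsilon'$ be large. By Corollary 4.5 there is $\rho\ge1$ such that, for every unit vector $u$, with probability greater than $1-\delta^J$,
$$S\to\{|\langle\pi,u\rangle|\ge w\}\quad\text{within }\{|\pi|\le\varepsilon'w\rho\}.\tag{6.1}$$

For $\zeta$ in the closed unit disk, let $L_\zeta$ multiply by $1/w$ along the line through $\sqrt\zeta$, and by $1/(w\rho^{|\zeta|})$ along the perpendicular line. At $\zeta=0$ any line may be used. Then $L_\zeta$ is continuous in $\zeta$. Call a unit vector $v$ a *direction for $\zeta$* if
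$$\mathbf P_p\bigl[S\to\{|L_\zeta\pi-v|\le3\varepsilon'\}\text{ within }\{|L_\zeta\pi|\le1+\varepsilon'\}\bigr]>1-\delta.$$

Take a path as in (6.1), with $u$ parallel to $\sqrt\zeta$. Stop it at its first vertex with $|L_\zeta\pi|\ge1$. At that vertex $|L_\zeta\pi|\le1+\varepsilon'$. By the square-root trick, every $\zeta$ has a direction $v(\zeta)$.

If $|\zeta|=1$, then the component of $L_\zeta\pi$ perpendicular to $\sqrt\zeta$ is at most $\varepsilon'$ along the path. So the path stops within $2\varepsilon'$ of one of the points $\pm\sqrt\zeta$. We may therefore choose the directions so that $v(\zeta)^2=\zeta$ whenever $|\zeta|=1$.

Triangulate a polygon inscribed in the unit circle, with short sides, so finely that $\|L_\zeta L_{\zeta'}^{-1}-I\|\le\varepsilon'$ for adjacent vertices $\zeta,\zeta'$. Suppose that adjacent values of $v^2$ always differ by less than $120^\circ$. Then the increments of $\arg v^2$ sum to zero around every triangle. But they sum to a full turn around the boundary, a contradiction.

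So for some adjacent $\zeta,\zeta'$, the lines of $v_1=v(\zeta)$ and $v_2=v(\zeta')$ meet at an angle of at least $60^\circ$. Take $L=L_\zeta$. □

We now renormalize. Recording conditional connection probabilities at each step, instead of open seeds, is an idea of Kozma and Nitzan [12].

PROOF OF THEOREM 1.1(b). Let $\varepsilon=10^{-3}$, and let $\delta$ be small. Take $S$ from Lemma 6.1. Let $k$ bound the size of its bushes, and take $N$ from Proposition 4.4. Choose $w$ large, with $(N+k+c_0)/w\le\varepsilon$, and then take $L,v_1,v_2$ from the lemma. Write $D(\xi,r)=\{x:|L\pi(x)-\xi|\le r\}$. Translating by $\gamma_x$, we see that for all $q$ near $p$, all $x\in V$ and $i=1,2$,
$$\mathbf P_q\bigl[S_x\to D(L\pi(x)+v_i,2\varepsilon)\text{ within }D(L\pi(x),3)\bigr]>1-\delta.\tag{6.2}$$
We show that every such $q$ percolates.

Put $u_1=30(2v_1+v_2)$ and $u_2=30(v_1+2v_2)$. For $z\in\mathbb Z_{\ge0}^2$, let
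$$c_z=z_1u_1+z_2u_2,\qquad P_z=c_z+[-\tfrac12,\tfrac12)u_1+[-\tfrac12,\tfrac12)u_2.$$
The *block* $E_z$ is the set of edges whose tail is mapped into $P_z$ by $L\pi$. The blocks are disjoint. Let $Z_z=D(c_z,2)$. The *successors* of $z$ are $z+(1,0)$ and $z+(0,1)$.

Define $\delta_0=0$, $\delta_{j+1}=2\delta+\delta_j^{1/7}$ and $\eta=\delta_{100}$. Then $\eta\to0$ as $\delta\to0$. We claim that for each successor $z'$ of $z$ and each $x\in D(c_z,3)$,
$$\mathbf P_q[S_x\to Z_{z'}\text{ using }E_z\cup E_{z'}]\ge1-\eta.\tag{6.3}$$

Let $\xi_0=L\pi(x)$. In the basis $v_1,v_2$, one coordinate of $c_{z'}-\xi_0$ is within 4 of 30 and the other is within 4 of 60. Round them to the nearest integers. This gives a sequence $\xi_0,\dots,\xi_n$ with steps in $\{v_1,v_2\}$, with $n\le100$ and $|\xi_n-c_{z'}|\le1$. We order the steps so that the sequence stays within distance 5 of the segment $[c_z,c_{z'}]$. This segment is at distance more than 12 from the complement of $P_z\cup P_{z'}$.

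Close all edges outside $E_z\cup E_{z'}$. We show by backward induction on $j$ that
$$\mathbf P_q[S_y\not\to Z_{z'}]\le\delta_{n-j}\qquad\text{for all }y\in D(\xi_j,3j\varepsilon).$$
For $j=n$ we have $y\in Z_{z'}$. For $j<n$, put $Z=D(\xi_{j+1},(3j+2)\varepsilon)$. By (6.2), $S_y\to Z$ with probability at least $1-\delta$. Also $d(S_y,Z)>N$ and $Z^*\subset D(\xi_{j+1},3(j+1)\varepsilon)$. So (4.5) gives the induction step. The case $j=0$ is (6.3).

Fix a small $\alpha>0$, and let $A=S_o$. We go through the sites $z$ in order of increasing $z_1+z_2$. We examine $z$ if it is the origin or a successor of a good site. To examine $z$, we reveal $E_z$. We then call $z$ *good* if both of the following hold.

(i) $A\to Z_z$ using the revealed blocks.

(ii) For each successor $z'$, the conditional probability that $A\to Z_{z'}$, using the revealed blocks and $E_{z'}$, is at least $1-\alpha$.

By (6.3) and Markov's inequality, the origin is good with probability at least $1-2\eta/\alpha$.

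Now condition on the history just before a site $z\ne0$ is examined. The blocks of $z$ and of its successors are still unrevealed. By (ii) for a good predecessor, (i) fails with probability at most $\alpha$.

Fix a successor $z'$. Consider the product measure in which the revealed edges keep their states, $E_z\cup E_{z'}$ has law $\mathbf P_q$, and all other edges are closed. Since $Z_z^*\subset D(c_z,3)$, we get from (4.5) and (6.3) that
$$\mathbf P[A\to Z_z,\ A\not\to Z_{z'}]\le\delta+\eta^{1/7}.$$
By Markov's inequality, $z$ fails to be good with conditional probability at most
$$\alpha+2(\delta+\eta^{1/7})/\alpha.$$

Choosing first $\alpha$ and then $\delta$ makes this as small as we wish. Given that the origin is good, the good sites then dominate the cluster of the origin in supercritical oriented site percolation on $\mathbb Z_{\ge0}^2$. So there are infinitely many good sites with positive probability. On this event $\mathcal C(A)$ is infinite, by (i). □

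**7. Groups of similarities.** In case (c) we show that the expected cluster size is infinite near $p$. This is enough by sharpness of the phase transition. We recall the proof of Duminil-Copin and Tassion [8], to show that it applies to digraphs.

LEMMA 7.1. *If $q$ does not percolate and $0<s<1$, then $\mathbf E_{sq}|\mathcal C(x)|<\infty$ for all $x$.*

PROOF. For finite $W\ni x$, let
$$\phi_t(x,W)=\sum_{e\text{ leaving }W}tq_e\,\mathbf P_{tq}[x\to\text{the tail of $e$ within }W].$$
Suppose that some $x$ has $\phi_s(x,W)\ge1$ for all $W$. For finite $\Lambda\ni x$, put $g(t)=\mathbf P_{tq}[x\to\Lambda^c]$. Let $\mathcal W$ be the set of vertices that do not reach $\Lambda^c$. The event $\mathcal W=W$ is independent of the edges inside $W$. On this event, an edge leaving $W$ is pivotal if $x$ reaches its tail within $W$. Russo's formula therefore gives $g'(t)\ge(1-g(t))/t$ for $s\le t<1$. Hence $g(1)\ge1-s$ for every $\Lambda$, so $q$ percolates, a contradiction.

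Thus every $x$ has a set $W_x$ with $\phi_s(x,W_x)\le\phi<1$ and $|W_x|\le C$. The constants are uniform because there are finitely many orbits. By the BK inequality, $m=\sup_x\mathbf E_{sq}|\mathcal C(x)\cap\Lambda|$ satisfies $m\le C+\phi m$ for every finite $\Lambda$. □

PROOF OF THEOREM 1.1(c). We shall steer a seed into each of 29 well-separated parts of $X_+$ or $X_-$. By (4.6), each part will cost a factor of at most 28.

*Constants.* Let $X$ be one of the two spaces, with metric $\rho$, exponent $\kappa$ and a base point $a_0$. Suppose that some $g\in\Sigma$ contracts $X$, and let $a$ be its fixed point. Since $\Sigma$ generates $\Gamma$, some $g'\in\Sigma$ moves $a$. So for every $b\in X$, one of $b$ and $g'b$ is at distance at least a fixed positive constant from $a$. Its images under $1,g,\dots,g^{28}$ are then uniformly separated.

Hence there are a finite set $\Theta\subset\Sigma$ containing the identity, and $\tau>0$, with the following property:

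(∗) If $U\subset X$ has diameter at most $2\tau$, then 29 of the sets $\vartheta U$, $\vartheta\in\Theta$, have mutual distances at least $\tau$.

Since $X$ is doubling, it can be partitioned into countably many *cells* of diameter at most $2\tau$, colored with a finite number $Q$ of colors, so that cells of one color have mutual distances at least $\tau$.

Put $C_2=C_1+\kappa+1$, with $C_1$ from Corollary 4.5. Choose $n$ with $\kappa n/2\ge C_2+2$. Define $\delta_0=0$ and $\delta_{j+1}=3\delta+\delta_j^{1/7}$, and choose $\delta\le1/4$ so small that $\delta_n<4^{-29Q}$. We make these choices so that they serve for each of $X_\pm$ on which $\Sigma$ has a contraction.

Take a seed $S^0$ with $\mathbf P_p[|\mathcal C(S^0)|=\infty]\ge1-\delta^2/2$. Then $S=\Theta S^0$ is also a seed. We use the bushes of $S$, and the corresponding $N$ from Proposition 4.4. Finally, let $w$ be large in terms of all these choices.

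*Going deep.* Apply Corollary 4.5 and the square-root trick to $W=\{|\pi|<w\}$. After changing the sign of $\chi$ if necessary, we get a set $Z\subset\{\pi\ge w\}$, within $G_W$-distance $e^{C_1w}$ of $S^0$, such that $\mathbf P_p[S^0\to Z]\ge1-\delta$. In particular $\chi$ is positive somewhere on $\Sigma$, and we work with $X=X_+$. For all $q$ near $p$ we have $\mathbf P_q[S^0\to Z]\ge1-2\delta$. Fix such a $q$.

Let
$$\Gamma_j=\{\gamma:\chi(\gamma)\ge jw/2,\ \rho(\gamma a_0,a_0)\le je^{C_2w}\}.$$
Then $\Gamma_1\Gamma_j\subset\Gamma_{j+1}$. For adjacent $x,y$, the element $\gamma_x^{-1}\gamma_y$ lies in a fixed compact set, so $\rho(\gamma_xa_0,\gamma_ya_0)=O(e^{-\kappa\pi(x)})$. Every $x\in Z^*$ is joined to $o$ by an undirected path of length $O(e^{C_1w})$ on which $\pi\ge-w-1$. Hence $\gamma_x\in\Gamma_1$ for all $x\in Z^*$. Since $S_x\supset\gamma_xS^0$, induction on $j$ and (4.5) give
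$$\mathbf P_q[S^0\not\to\Gamma_jo]\le\delta_j.$$

*Splitting.* We claim that there are sets $U_1,\dots,U_{29}\subset X$, with mutual distances at least $\tau$, such that
$$\mathbf P_q[S\to Z_i]\ge\tfrac12,\qquad\text{where }Z_i=\{\gamma o:\gamma\in\Theta\Gamma_n,\ \gamma a_0\in U_i\}.\tag{7.1}$$
Say that $U\subset X$ is *missed* if $S^0\not\to\{\gamma o:\gamma\in\Gamma_n,\ \gamma a_0\in U\}$. If some cell is missed with probability at most $1/2$, then the claim follows from (∗), because $S\supset\vartheta S^0$ for all $\vartheta\in\Theta$.

Otherwise, every cell is missed with probability more than $1/2$. By the square-root trick, some finite union of cells of one color is missed with probability less than $4^{-29}$. Sort these cells into groups one at a time. Complete a group as soon as it is missed with probability at most $1/2$. By Harris's inequality, each completed group is missed with probability at least $1/4$. If at most 28 groups were completed, the whole union would be missed with probability at least $4^{-28}/2$. So at least 29 groups are completed, and they satisfy (7.1).

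*Counting.* Let $\Omega\subset X$ be the ball of radius $e^{(C_2+1)w}$ about $a_0$, and let $Y_i=\{\gamma_x:x\in Z_i^*\}$. An element of $Y_i$ has the form $\gamma\gamma'$, where $\gamma\in\Theta\Gamma_n$, $\gamma a_0\in U_i$, and $\gamma'$ lies in a compact set that does not depend on $w$. By the choice of $n$, it maps $\Omega$ to within $O(e^{-w})$ of $\gamma a_0$. So for large $w$ the sets $Y_i\Omega$ are disjoint subsets of $\Omega$.

Define $T_0=\{o\}$ and $T_{j+1}=\bigcup_iY_iT_j$. The stabilizer of $o$ is compact, so $\gamma o\in T_0$ implies $\gamma a_0\in\Omega$. By induction, $\gamma o\in Y_iT_j$ implies $\gamma a_0\in Y_i\Omega$. Hence, for each $j$, the 29 sets $Y_iT_j$ are disjoint.

Let $m_j=\mathbf E_q|\mathcal C(S)\cap T_j|$, so that $m_0=1$. For $x\in Z_i^*$ we have $S_x\supset\gamma_xS$ and $Y_iT_j\supset\gamma_xT_j$. Therefore $\mathbf E_q|\mathcal C(S_x)\cap Y_iT_j|\ge m_j$. Also $d(S,Z_i)>N$ for large $w$. Apply (4.6) with $\nu$ the counting measure on the one-point subsets of $Y_iT_j$, and sum over $i$. By (7.1),
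$$m_{j+1}\ge29\cdot\frac{1/2-1/4}7\,m_j=\frac{29}{28}\,m_j.$$

So $\mathbf E_q|\mathcal C(S)|=\infty$ throughout an open neighborhood of $p$. If $q$ is in this neighborhood, then so is $sq$ for some $s<1$. By Lemma 7.1, $q$ percolates. □

REMARK 7.2. The proof uses only the space on the side through which the seed leaves $W$. Suppose that $V$ is the vertex set of a regular tree of degree at least 3, and that $\Gamma$ acts transitively on the tree and fixes an end, as for the grandmother graph. Suppose also that $p_e<1$ for all $e$. To move $w$ levels toward the fixed end, a path from $S^0$ must cross a linear number of disjoint cutsets of bounded size. This has probability tending to 0 as $w\to\infty$, so the other side is selected. The space of the remaining ends serves as $X_+$, and again all parameters near $p$ percolate.
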